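\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumitem}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\MC}{\mathsf{MC}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CA}{\mathcal{A}}
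\newcommand{\dA}{d\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\hC}{\widehat{\mathcal{C}}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\op}{\mathrm{op}}
\renewcommand{\o}{\otimes}

\title{Stable geometric categories and hidden smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  In characteristic zero, we show that an underived algebraic stack of
  stable $\infty$-categories, subject to mild finiteness conditions,
  has a unique differential graded structure and a unique derived
  enhancement. Its formal neighbourhoods are nerves of differential
  graded algebras.
\end{abstract}

\maketitle

This paper concerns moduli problems whose objects form a stable
$\infty$-category. Fix an algebraically closed field $\K$ of
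characteristic zero, and let $\CA$ be the category of finitely
generated commutative $\K$-algebras. A \textbf{stack} is an \'etale
sheaf of spaces on $\CA$. It is \textbf{geometric} if it is an Artin
$n$-stack of finite type for some $n$, with quasi-compact iterated
diagonals. By Pridham \cite{Pridham}, these are the stacks presented
by $k$-groupoids in affine schemes of finite type, the covers being
the smooth surjections. A stack is \textbf{locally geometric} if it is
a filtered union of open geometric substacks.

Behrend and Getzler \cite{BG} developed a theory of higher categories
in this underived setting. Their main example is the nerve
\begin{equation*}
  N_nA = \MC(C^\bullet(\Delta^n)\o A)
\end{equation*}
of a differential graded algebra $A$. To\"en and Vaqui\'e \cite{TVa}
associated to each differential graded category of finite type a
locally geometric derived stack of objects. In both theories, a
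differential graded structure is given at the outset, and geometry is
constructed from it. The derived structure appears to be a further
piece of information, and in \cite{BG} it is left for a sequel.

We prove that the process may be reversed: the underived geometry of a
stable category produces both the differential graded structure and
the derived structure, and leaves no freedom in either.

Let $\St$ be the $\infty$-category of small idempotent complete stable
$\infty$-categories and exact functors. Borrowing the notation of
\cite{BG}, we write $\GG$ for the passage to the maximal
$\infty$-groupoid.

\begin{definition*}
  A \textbf{stable geometric category} is a functor $\CC:\CA\to\St$
  with the following properties:
  \begin{enumerate}[label=(S\arabic*)]
  \item \label{S1} $\CC$ is an \'etale sheaf;
  \item \label{S2} its stack of objects $\GG(\CC)$ is locally
    geometric;
  \item \label{S3} for each $E\in\CC(R)$, there is an integer $n_0$
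    such that $\Ext^n(E_x,E_x)=0$ for all $n\ge n_0$ and all
    $\K$-points $x$ of $\Spec R$;
  \item \label{S4} no nonzero object of $\CC(\K)$ has a finite
    endomorphism ring.
  \end{enumerate}
  A morphism of stable geometric categories is a natural
  transformation.
\end{definition*}

Examples are the perfect complexes on a smooth proper variety, the
complexes of local systems on a finite CW complex, and, more
generally, the pseudo-perfect modules over a differential graded
category of finite type \cite{TVa}. The definition does not ask that
$R$, or even $\K$, act on the morphisms of $\CC(R)$. Nor does it
relate the deformations of an object to its self-extensions.

A \textbf{linear structure} on $\CC$ is a structure of module over the
functor $\Perf:R\mapsto\Perf(R)$. This makes each $\CC(R)$ a
differential graded category over $R$, compatibly with change of
rings.

\begin{theorem*}
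  A stable geometric category has a unique linear structure, and every
  morphism of stable geometric categories is linear in a unique way.
  The complexes $\RHom(E,F)$ are perfect, and commute with base
  change.
\end{theorem*}

Here and below, ``unique'' means that the space of choices is
contractible. The starting point of the proof is Breen's observation
\cite{Breen} that, in characteristic zero, additive maps and
extensions of the sheaf $\CO$ are linear; Simpson
\cite[Section~3.9]{Simpson} applied it to higher stacks. In Simpson's
work, and in that of Aranha and Pstr\k{a}gowski \cite{AP} and Monier
\cite{Monier}, one begins with a module or a complex and recovers it
from the associated stack. Our problem is to show that there is a
complex in the first place.

Let $\dA$ be the $\infty$-category of simplicial commutative
$\K$-algebras $R$ such that $\pi_0R$ lies in $\CA$ and
$\bigoplus_n\pi_nR$ is a finite $\pi_0R$-module. A \textbf{square-zero
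  square} is a pullback square in $\dA$ of the form
\begin{equation*}
  R' = R\times_{R\oplus I[1]}R ,
\end{equation*}
where $I$ is a connective $R$-module, and the two morphisms to
$R\oplus I[1]$ are the zero section and a derivation. A functor on
$\dA$ is \textbf{cohesive} if it takes these squares to pullbacks.
Every derived Artin stack is cohesive.

\begin{definition*}
  A \textbf{derived stable geometric category} is an \'etale sheaf
  $\CD:\dA\to\St$ such that $\GG(\CD)$ is cohesive, and whose
  restriction $t_0\CD$ to $\CA$ is a stable geometric category.
\end{definition*}

Our main result is the following.

\begin{theorem*}
  \mbox{}
  \begin{enumerate}[label=\roman*)]
  \item The functor $t_0$ is an equivalence from the $\infty$-category
    of derived stable geometric categories to the $\infty$-category of
    stable geometric categories.
  \item A derived stable geometric category $\CD$ has a unique linear
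    structure, and $\GG(\CD)$ is a locally geometric derived stack.
    Its tangent complex at $E$ is the perfect complex $\RHom(E,E)[1]$.
  \end{enumerate}
\end{theorem*}

Kontsevich's principle of hidden smoothness \cite{Kontsevich} predicts
that a moduli space is the truncation of a natural derived space with
perfect tangent complex. A stack by itself has many derived
enhancements, so the principle is usually verified one moduli problem
at a time. Axiomatic treatments of moduli of objects take the linear
structure \cite{DGT}, or the derived structure \cite{Joyce}, as part
of the data. The theorem proves the principle for all stable geometric
categories at once, and shows that exactly one enhancement is
compatible with the categorical structure. For the examples of
\cite{TVa}, it is the one constructed there. If a linear structure is
given, the theorem holds in every characteristic
(Theorem~\ref{equivalence}).

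The theorem has consequences whose statements do not mention derived
geometry. The stack $\GG(\CC)$ has a canonical obstruction theory; its
tangent space at $E$ is $\Ext^1(E,E)$, and it is smooth at $E$ if
$\Ext^2(E,E)$ vanishes. A morphism which is fully faithful on
$\K$-points induces an open immersion of the stacks of objects. We
also obtain a converse to the construction of the nerve.

\begin{theorem*}
  Let $\CC$ be a stable geometric category, let $E\in\CC(\K)$, and let
  $A$ be the differential graded algebra $\RHom(E,E)$.
  \begin{enumerate}[label=\roman*)]
  \item The space of deformations of $E$ over a local Artin algebra
    $(R,\m)$ in $\CA$ is naturally equivalent to the nerve
    $N_\bullet(A\o\m)$.
  \item If $\K$ is uncountable and $E$ generates $\CC(\K)$ as a thick
    subcategory, then $\CC(R)\simeq\Perf(A\o R)$, naturally in $R$.
  \end{enumerate}
\end{theorem*}

To construct the derived enhancement, we embed $\CC$ in a category
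$\hC$ of functors from $\CC^\op$ to perfect complexes, which makes
sense over derived algebras. The essential point, proved in
Section~3, is that an infinitesimal deformation of a representable
functor is representable. Stability is used throughout, and we make no
claim about nonlinear moduli problems. Nor do we treat the Banach
analytic setting mentioned in \cite{BG}.

Tensor products of complexes are derived, and unadorned tensor
products of $\K$-algebras are over $\K$. We write $\Map$ for mapping
spaces and $\map$ for mapping spectra.

\section{Geometric spectra}

Let $R\in\CA$, let $S=\Spec R$, and let $\CA_R$ be the category of
finitely generated $R$-algebras. Denote by $\CO$ the sheaf of ring
spectra $B\mapsto B$ on $\CA_R$. A complex $Q$ of $R$-modules
determines a sheaf of spectra
\begin{equation*}
  Q\o\CO : B\mapsto Q\o_RB .
\end{equation*}

\begin{definition}
  A \textbf{geometric spectrum} over $R$ is an \'etale sheaf of
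  spectra $H$ on $\CA_R$ such that the stack $H_n=\Omega^\infty(H[n])$
  is geometric for every $n$.
\end{definition}

If $Q$ is perfect, then $Q\o\CO$ is geometric \cite{TVa}. Geometric
spectra are closed under shifts and fibres. Since geometric stacks are
truncated, the homotopy sheaves $\pi_jH$ vanish for large $j$, and $H$
vanishes if all of them do.

The aim of this section is the following theorem. If $x:R\to\K$ is a
$\K$-point of $S$, we write $H(x)$ for the value of $H$ on $x$.

\begin{theorem}
  \label{spectra}
  Let $H$ be a geometric spectrum over $R$. Suppose that there is an
  integer $n_0$ such that, for every $\K$-point $x$, the groups
  $\pi_jH(x)$ are $\Q$-vector spaces and vanish for $j\le-n_0$. Then
  $H\simeq Q\o\CO$ for a perfect complex $Q$.
\end{theorem}

Write $[-,-]$ for the internal Hom of presheaves of spectra on
$\CA_R$. We call $H$ \textbf{local} if evaluation at the unit
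$[\CO,H]\to H$ is an equivalence. The next lemma is the form of
Breen's observation which we need.

\begin{lemma}
  \label{Breen}
  The sheaf $Q\o\CO$ is local for every complex $Q$. In particular, if
  $P$ is perfect, then $\map(P\o\CO,Q\o\CO)\simeq\RHom_R(P,Q)$.
\end{lemma}
\begin{proof}
  The forgetful functor from connective complexes of abelian groups to
  spectra preserves sifted colimits, so it is left Kan extended from
  the category of finitely generated free abelian groups $L$. On
  $B$-algebras, the functor $B'\mapsto\Map(L,B')$ is corepresented by
  $B\o_\Z\Sym L$. Hence, for any presheaf $H$,
  \begin{equation}
    \label{lattice}
    [\CO,H](B) \simeq
    \Nat\bigl( L\mapsto L \,,\, L\mapsto H(B\o_\Z\Sym L) \bigr) ,
  \end{equation}
  the spectrum of natural transformations between two functors from
  these groups to spectra.

  For $H=Q\o\CO$, the second functor is the sum of the functors
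  $(Q\o_RB)\o_\Z\Sym^jL$. Multiplication by $2$ on $L$ induces a
  natural endomorphism $\sigma$ of every functor of $L$, commuting
  with all natural transformations. The endomorphism $\sigma-2$ is
  zero on the functor $L\mapsto L$. It acts on the $j$th summand as
  $2^j-2$, so it is invertible on the sum of the terms with $j\ne1$.
  Thus only the term $j=1$ contributes. This term is an additive
  functor, and $L\mapsto L$ is the additive functor corepresented by
  $\Z$. By the Yoneda lemma, \eqref{lattice} is $Q\o_RB$, the
  identification being evaluation at the unit.
\end{proof}

We first consider geometric spectra over a field.

\begin{lemma}
  \label{field}
  Let $H$ be a geometric spectrum over an algebraically closed field
  $F$ of characteristic zero. Then each sheaf $\pi_jH$ is a smooth
  commutative algebraic group. If the groups $\pi_jH(F)$ are
  $\Q$-vector spaces, and vanish for $j\ll0$, then $H\simeq V\o\CO$
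  for a perfect complex $V$.
\end{lemma}
\begin{proof}
  Suppose that $\pi_jH=0$ for $j>m$. Then $\pi_mH=H_{-m}$ is a group
  algebraic space of finite type over $F$, hence a smooth algebraic
  group. For $m+n\ge0$, the stack $(\tau_{<m}H)_n$ is the quotient of
  $H_n$ by the smooth geometric group stack $K(\pi_mH,m+n)$, and for
  $m+n<0$ it is a point. Thus $\tau_{<m}H$ is geometric, and the first
  assertion follows by descending induction.

  A commutative algebraic group whose group of $F$-points is uniquely
  divisible is connected and has no torsion. By Chevalley's theorem,
  it is a vector group. Under the hypotheses of the second assertion,
  $H$ is therefore a finite extension of sheaves $\CO^a[j]$. Its
  Postnikov invariants vanish, because $\map(\CO,\CO)=F$ by
  Lemma~\ref{Breen}.
\end{proof}

\begin{lemma}
  \label{section}
  Let $H$ be a geometric spectrum over $R$. If $\pi_{-n}H(x)=0$ for
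  every $\K$-point $x$, then $H_n$ is smooth over $S$, and
  $\pi_{-n}H=0$. In particular, if $H(x)=0$ for every $x$, then $H=0$.
\end{lemma}
\begin{proof}
  It suffices to show that the zero section $S\to H_n$ is a smooth
  surjection. By Lemma~\ref{field}, the fibre of $H_n$ over $x$ is a
  connected sheaf, and its loop stack is smooth. Thus the zero section
  is a smooth surjection on each closed fibre.

  Choose smooth atlases $U\to H_n$ and $V\to S\times_{H_n}U$. The
  scheme $V$ is smooth over $S$, and $V\to U$ is smooth and surjective
  on the closed fibres over $S$. By the fibrewise criterion for
  smoothness \cite[17.8.2]{EGA}, it is a smooth surjection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectra}]
  We construct a logarithm on a high delooping of $H$. Applying
  Lemma~\ref{section} to the cofibre of multiplication by a positive
  integer, we see that such integers act invertibly on $H$. Choose $m$
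  such that $\pi_jH=0$ for $j>m$. Choose $n\ge n_0$ so large that the
  integer $c=n-n_0+1$ satisfies
  \begin{equation}
    \label{range}
    2c-1 > n+m .
  \end{equation}
  By Lemma~\ref{section}, the stack $G=H_n$ is smooth over $S$, and
  the homotopy sheaves of $H[n]$ lie in degrees $[c,n+m]$. The
  Freudenthal suspension theorem, applied to stalks, shows that the
  fibre of the counit
  \begin{equation}
    \label{counit}
    \Sigma^\infty G \longrightarrow H[n]
  \end{equation}
  is $2c$-connective.

  Let $\Lambda$ be the restriction of the cotangent complex of $G/S$
  to the zero section. It is perfect, and by Lemma~\ref{field} its
  closed fibres lie in cohomological degrees $[c,n+m]$. It is
  therefore represented by a complex of finite projective modules in
  these degrees.

  For an $R$-module $M$, let $C(M)$ be the cohomology complex of the
  pair $(G,S)$ with coefficients in the pullback of $M$.
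  Differentiation at the zero section gives a fibre sequence
  \begin{equation*}
    D(M) \longrightarrow C(M) \xrightarrow{\ d\ } \Lambda\o_RM .
  \end{equation*}
  We may compute $C(M)$ on a hypercover of $G$ by affine schemes
  smooth over $S$. Thus $D$ takes short exact sequences to fibre
  sequences, and commutes with filtered colimits. We claim that $D(M)$
  lies in cohomological degrees at least $2c$.

  Suppose first that $M$ is an algebraically closed field $F$ over
  $R$. Then $C(F)$ is the reduced cohomology of the fibre $G_F$. By
  Lemma~\ref{field}, the base change of $H[n]$ to $F$ has the form
  $V\o\CO$. By \eqref{counit} and Lemma~\ref{Breen}, the morphism
  \begin{equation*}
    V^\vee \simeq \map(V\o\CO,\CO) \longrightarrow C(F)
  \end{equation*}
  has its cofibre in degrees at least $2c$. Its composition with $d$
  is an equivalence, so this cofibre is $D(F)$.

  The claim follows for each residue field $\kappa(\p)$, which is a
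  summand of its algebraic closure. The module $\kappa(\p)/(R/\p)$ is
  a filtered union of finite extensions of modules $R/\mathfrak{q}$
  with $\mathfrak{q}\supsetneq\p$. By noetherian induction, the claim
  holds for this module, hence for $R/\p$, and hence for all modules.

  By \eqref{range}, every morphism $\Lambda\to D(R)[1]$ is zero. Thus
  $d$ has a section $\Lambda\to C(R)$, which amounts to a morphism
  $\Sigma^\infty G\to\Lambda^\vee\o\CO$. The homotopy sheaves of the
  target vanish above degree $n+m$, so this morphism factors through
  \eqref{counit}. We obtain a morphism
  \begin{equation*}
    \lambda : H[n] \longrightarrow \Lambda^\vee\o\CO
  \end{equation*}
  whose differential at the zero section is an equivalence. Over a
  $\K$-point, $\lambda$ is linear, by Lemmas~\ref{Breen} and
  \ref{field}, so it agrees with its differential and is an
  equivalence. The fibre of $\lambda$ vanishes by
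  Lemma~\ref{section}.
\end{proof}

\section{Linear structures}

We now apply Theorem~\ref{spectra} to the morphisms of a stable
geometric category. If $E$ and $F$ are objects of a stable
$\infty$-category, the morphism
\begin{equation*}
  \Map(E,F) \longrightarrow \Aut(E\oplus F) , \qquad
  f \mapsto \begin{pmatrix} 1 & 0 \\ f & 1 \end{pmatrix} ,
\end{equation*}
has a retraction, which extracts the lower left entry. Both are
natural with respect to exact functors. This proves the following
lemma.

\begin{lemma}
  \label{core}
  An exact functor $\Phi$ between stable $\infty$-categories is an
  equivalence if $\GG(\Phi)$ is.
\end{lemma}

For $E,F\in\CC(R)$, let $H(E,F)$ be the sheaf $B\mapsto\map(E_B,F_B)$
on $\CA_R$.

\begin{proposition}
  \label{Hom}
  If $\CC$ is a stable geometric category, then $H(E,F)\simeq Q\o\CO$
  for a perfect complex $Q$. In particular, $H(E,F)$ is local.
\end{proposition}
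\begin{proof}
  The stack $H(E,F)_n$ is a retract of the stack of automorphisms of
  $E\oplus F[n]$, which is geometric by \ref{S2}. The simplicial set
  indexing idempotents has finite skeleta, so a retract of a truncated
  stack is a finite limit of copies of it. Thus $H(E,F)$ is a
  geometric spectrum.

  Let $C$ be the cone of multiplication by a positive integer $\ell$
  on an object of $\CC(\K)$. Its endomorphism ring is killed by
  $\ell^2$. By Lemma~\ref{field}, this ring is the group of points of
  an algebraic group, so it is finite, and $C=0$ by \ref{S4}. Hence
  the groups of morphisms of $\CC(\K)$ are $\Q$-vector spaces. The
  remaining hypothesis of Theorem~\ref{spectra} is \ref{S3} for
  $E\oplus F$.
\end{proof}

The functors $\CA\to\St$ form a closed symmetric monoidal
$\infty$-category, in which $\Perf$ is a commutative algebra. Its
internal Hom will also be denoted $[-,-]$.

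\begin{lemma}
  \label{coinduced}
  Let $\CC:\CA\to\St$ be a functor such that $H(E,E)$ is local for
  every $R$ and every $E\in\CC(R)$. Then evaluation at the unit
  $[\Perf,\CC]\to\CC$ is an equivalence. The same holds with $\dA$ in
  place of $\CA$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{core}, we need only show that, for $E\in\CC(R)$, the
  space of morphisms $\Perf\to\CC$ on $R$-algebras taking the unit to
  $E$ is contractible. The functor $\Perf$ from ring spectra to
  objects of $\St$ with a marked object is left adjoint to the
  formation of endomorphisms \cite[Section~4.8.5]{HA}. The space in
  question is therefore the space of morphisms of presheaves of ring
  spectra $\CO\to H(E,E)$.

  The local presheaves are the right orthogonal of the tensor ideal
  generated by the cofibre of the unit $\mathbb{S}\to\CO$. The
  localization onto them is thus symmetric monoidal
  \cite[Proposition~2.2.1.9]{HA}, and it inverts $\mathbb{S}\to\CO$.
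  Hence the space of algebra morphisms from $\CO$ to $H(E,E)$ is the
  same as that from $\mathbb{S}$, which is contractible.
\end{proof}

The following definition makes sense in any characteristic.

\begin{definition}
  A \textbf{linear geometric category} is a $\Perf$-module
  $\CC:\CA\to\St$ satisfying \ref{S1} and \ref{S2}, such that, for
  $E,F\in\CC(R)$, the complex $\RHom(E,F)$ is perfect over $R$ and
  commutes with base change. Morphisms are morphisms of
  $\Perf$-modules.
\end{definition}

\begin{theorem}
  \label{linear}
  The forgetful functor from linear geometric categories to stable
  geometric categories is an equivalence.
\end{theorem}
\begin{proof}
  A linear geometric category evidently satisfies \ref{S3} and
  \ref{S4}. Conversely, let $\CC$ be a stable geometric category. By
  Proposition~\ref{Hom} and Lemma~\ref{coinduced}, $\CC$ underlies the
  coinduced module $[\Perf,\CC]$. For this module structure, and any
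  $\Perf$-module $\CX$, we have
  \begin{equation*}
    \Map_{\Perf}(\CX,\CC) \simeq \Map(\CX,\CC) .
  \end{equation*}
  Taking $\CX$ to be $\CC$ with any other module structure, we see
  that the two structures are equivalent in a unique way. The formula
  then shows that the forgetful functor is fully faithful.

  The same argument shows that a local presheaf of spectra has a
  unique $\CO$-module structure. Thus the equivalence
  $H(E,F)\simeq Q\o\CO$ of Proposition~\ref{Hom} is $\CO$-linear,
  which means that $\RHom(E,F)$ is perfect and commutes with base
  change.
\end{proof}

\section{Deformations of representable functors}

In this section, $\CC$ is a linear geometric category, and the
characteristic of $\K$ is arbitrary.

The opposite $\CC^\op$ is a $\Perf$-module, by duality of perfect
complexes. The complexes $\RHom(E,F)$ are adjoint to the action of
$\Perf$, and their base change morphisms are invertible. They
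therefore form a bilinear pairing $\CC^\op\times\CC\to\Perf$, natural
in the base ring, and a linear morphism induces a morphism of these
pairings. (For the coherence of such parametrized adjoints, see
\cite{HHLN}.)

\begin{definition}
  For $R\in\dA$, let $\hC(R)$ be the $\infty$-category of morphisms of
  $\Perf$-modules on $\CA$
  \begin{equation*}
    N : \CC^\op \longrightarrow \Perf(-\o R) .
  \end{equation*}
\end{definition}

Thus $N$ assigns to each $B\in\CA$ and $E\in\CC(B)$ a perfect complex
$N(E)$ over $B\o R$. Although $R$ may be derived, only ordinary
algebras $B$ are involved. The functor $\hC:\dA\to\St$ is a
$\Perf$-module. For $R\in\CA$, the pairing gives the \textbf{Yoneda
  functor}
\begin{equation*}
  h : \CC(R) \longrightarrow \hC(R) , \qquad
  h_F(E) = \RHom(E_{B\o R},F_{B\o R}) .
\end{equation*}
We call the objects of its essential image \textbf{representable}.

Let $R\in\CA$ and $N\in\hC(R)$. If $B$ is an $R$-algebra and
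$E\in\CC(B)$, we may restrict $N(E)$ to the graph of $\Spec B\to\Spec
R$, obtaining a perfect complex
\begin{equation*}
  N\langle E\rangle = N(E)\o_{B\o R}B .
\end{equation*}

\begin{lemma}
  \label{Yoneda}
  There is a natural equivalence $\RHom(h_E,N_B)\simeq N\langle
  E\rangle$. In particular, $h$ is fully faithful.
\end{lemma}
\begin{proof}
  We may suppose that $B=R$. The functor $-\o R:\CA\to\CA_R$ is left
  adjoint to the forgetful functor. It follows that
  $N\mapsto N\langle-\rangle$ identifies $\hC(R)$ with the
  $\infty$-category of linear morphisms $\CC^\op\to\Perf$ on $\CA_R$.
  It takes $h_E$ to $\RHom(-,E)$.

  The latter $\infty$-category is the limit, over the arrows
  $B_1\to B_2$ in the twisted arrow category of $\CA_R$, of the
  $\infty$-categories of $B_1$-linear functors
  $\CC(B_1)^\op\to\Perf(B_2)$. By the Yoneda lemma for $\CC(B_1)$, the
  complex of morphisms from $h_E$ to $N$ in this term is
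  \begin{equation*}
    N\langle E_{B_1}\rangle\o_{B_1}B_2 \simeq N\langle E\rangle\o_RB_2 .
  \end{equation*}
  This depends only on $B_2$, so its limit may be taken over $\CA_R$.
  Since $R$ is initial in $\CA_R$, the limit is $N\langle E\rangle$.
\end{proof}

The next theorem is the source of the derived structure.

\begin{theorem}
  \label{nil}
  Let $R\in\CA$, and let $N\in\hC(R)$. If $N$ is representable over
  $R_{\mathrm{red}}$, then $N$ is representable.
\end{theorem}

The proof takes two lemmas. The first is where we use the geometricity
of $\GG(\CC)$.

\begin{lemma}
  \label{closed}
  Under the hypothesis of Theorem~\ref{nil}, there is an ideal
  $J\subset R$ such that, for $B\in\CA_R$, the object $N_B$ is
  representable if and only if $JB=0$.
\end{lemma}
\begin{proof}
  Let $W$ be the stack over $\Spec R$ whose $B$-points are the pairs
  $(E,\nu)$ with $E\in\CC(B)$ and $\nu:h_E\to N_B$. By
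  Lemma~\ref{Yoneda}, $W$ is the stack of sections of a perfect
  complex on $\GG(\CC)\times\Spec R$, so it is locally geometric. Let
  $Z\subset W$ be the substack on which $\nu$ is invertible.

  Over $R_{\mathrm{red}}$, we have $N=h_F$, and $\nu$ is a morphism
  from $E$ to $F$, with cone $C$. It is invertible precisely where the
  perfect complex $\RHom(C,C)$ vanishes, which is an open condition.
  In general, the values of the cone of $\nu$ are perfect complexes,
  so their vanishing may be tested modulo a nilpotent ideal. Hence $Z$
  is open in $W$.

  Since $h$ is fully faithful, $Z\to\Spec R$ is a monomorphism, and it
  is an isomorphism over $R_{\mathrm{red}}$. Thus $Z$ is an algebraic
  space which is a nilpotent thickening of an affine scheme, so it is
  affine. The homomorphism $R\to\CO(Z)$ is surjective modulo the
  nilradical of $R$, hence surjective. Its kernel is the ideal $J$.
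\end{proof}

The second lemma uses the familiar degeneration of an extension to a
direct sum. It is here that idempotent completeness is needed.

\begin{lemma}
  \label{Artin}
  Theorem~\ref{nil} holds if $R$ is a local Artin algebra.
\end{lemma}
\begin{proof}
  Since $R$ is finite-dimensional over $\K$, restriction of scalars
  takes $N$ to an object $\bar N$ of $\hC(\K)$. A composition series
  of $R$ exhibits $\bar N$ as a finite extension of copies of the
  representable object $N\o_R\K$. As $h$ is exact and fully faithful,
  $\bar N$ is representable. Complete the counit of the adjunction to
  a fibre sequence in $\hC(R)$:
  \begin{equation*}
    \bar N\o R \longrightarrow N \xrightarrow{\ \delta\ } N' .
  \end{equation*}
  The first two terms are representable over $\K$, hence so is $N'$.

  Let $P\in\hC(R[s])$ be the fibre of
  \begin{equation*}
    s\delta : N_{R[s]} \longrightarrow N'_{R[s]} .
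  \end{equation*}
  Over $R[s]_{\mathrm{red}}=\K[s]$, it is the fibre of a morphism
  between representable objects, so Lemma~\ref{closed} associates to
  it an ideal $J\subset R[s]$. Over $R[s,s^{-1}]$, it is equivalent to
  the representable object $\bar N\o R[s,s^{-1}]$. Since
  $R[s]\to R[s,s^{-1}]$ is injective, $J=0$, and $P$ is representable.

  Setting $s=0$, we find that $N\oplus N'[-1]$ is representable. Since
  $\CC(R)$ is idempotent complete, so is its essential image in
  $\hC(R)$, and $N$ is representable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nil}]
  By Lemma~\ref{Artin}, the ideal $J$ of Lemma~\ref{closed} lies in
  every power of every maximal ideal of $R$. By Krull's intersection
  theorem, it is zero.
\end{proof}

\section{Derived geometric categories}

Except in Proposition~\ref{derived-linear}, the characteristic of $\K$
remains arbitrary. We use three standard facts about square-zero
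squares.
\begin{enumerate}[label=(C\arabic*)]
\item \label{C1} The zero derivation gives a square-zero square
  $R\oplus I=R\times_{R\oplus I[1]}R$.
\item \label{C2} If $R'$ is $n$-truncated and $n>0$, there is a
  square-zero square $R'=R\times_{R\oplus I[1]}R$ with
  $R=\tau_{\le n-1}R'$ and $I=(\pi_nR')[n]$
  \cite[Lemma~2.2.1.1]{HAG}.
\item \label{C3} The functor $\Perf$ is cohesive: a compatible triple
  of perfect complexes is obtained by base change from its fibre
  product, which is perfect over $R'$
  \cite[Theorem~16.2.0.2, Proposition~16.2.3.1]{SAG}.
\end{enumerate}
By Lemma~\ref{core}, a functor $\CD:\dA\to\St$ is cohesive if and only
if $\GG(\CD)$ is. In that case, the presheaves $H(E,F)$ on the
$\infty$-category $\dA_R$ of $R$-algebras in $\dA$ are cohesive as
well.

\begin{definition}
  A \textbf{derived linear geometric category} is a $\Perf$-module
  $\CD:\dA\to\St$ which is a cohesive \'etale sheaf, and such that
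  $t_0\CD$ is a linear geometric category.
\end{definition}

The following lemma has no analogue for functors with values in
spaces, because a space is not determined by its loop space.

\begin{lemma}
  \label{vanishing}
  Let $H$ be a cohesive functor from $\dA_R$ to spectra. If $H$
  vanishes on discrete algebras, then $H=0$.
\end{lemma}
\begin{proof}
  Let $n>0$, and suppose that $H$ vanishes on $(n-1)$-truncated
  algebras. If $B$ is such an algebra and $M$ is a finite
  $\pi_0B$-module, then $H(B\oplus M)=0$. By \ref{C1},
  \begin{equation*}
    H(B\oplus M[j]) \simeq H(B\oplus M[j+1])[-1] ,
  \end{equation*}
  so $H(B\oplus M[j])=0$ for all $j\ge0$. By \ref{C2}, $H$ vanishes on
  $n$-truncated algebras.
\end{proof}

\begin{proposition}
  \label{derived-linear}
  In characteristic zero, the forgetful functor from derived linear
  geometric categories to derived stable geometric categories is an
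  equivalence.
\end{proposition}
\begin{proof}
  Let $\CD$ be a derived stable geometric category, and let
  $H=H(E,E)$, where $E\in\CD(R)$. Formula \eqref{lattice} holds on
  $\dA_R$, with the same proof. Adjoining polynomial variables
  preserves square-zero squares, so the fibre of $[\CO,H]\to H$ is
  cohesive. If $B$ is discrete, then \eqref{lattice} only involves the
  values of $H$ on discrete algebras, and the fibre vanishes on $B$ by
  Proposition~\ref{Hom}. By Lemma~\ref{vanishing}, $H$ is local. We
  conclude by Lemma~\ref{coinduced}, as in the proof of
  Theorem~\ref{linear}.
\end{proof}

\begin{lemma}
  \label{perfect}
  Let $\CD$ be a derived linear geometric category, and let
  $E,F\in\CD(R)$. Then $\RHom(E,F)$ is perfect over $R$, and commutes
  with base change.
\end{lemma}
\begin{proof}
  Write $H=H(E,F)$. The cofibre of $H(R)\o_RB\to H(B)$ is a cohesive
  functor of $B$. By Lemma~\ref{vanishing}, it suffices to show that
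  $H(R)$ is perfect and that this morphism is an equivalence for
  discrete $B$. For discrete $R$, this is part of the definition.

  In general, we argue by induction on the least $n$ such that $R$ is
  $n$-truncated. Use \ref{C2} to write $R=R_1\times_{R_0}R_2$, with
  $R_1$ and $R_2$ both $(n-1)$-truncated. By induction, $H(R_i)$ is
  perfect and $H(R_i)\o_{R_i}R_0\simeq H(R_0)$, for $i=1,2$. By
  \ref{C3}, the module
  \begin{equation*}
    H(R) \simeq H(R_1)\times_{H(R_0)}H(R_2)
  \end{equation*}
  is perfect, and $H(R)\o_RR_1\simeq H(R_1)$. Every morphism from $R$
  to a discrete algebra factors through $R_1$, and the result follows.
\end{proof}

\begin{proposition}
  \label{tangent}
  If $\CD$ is a derived linear geometric category, then $\GG(\CD)$ is
  a locally geometric derived stack, with tangent complex
  $\RHom(E,E)[1]$ at $E$.
\end{proposition}
\begin{proof}
  Let $E\in\CD(R)$. By \ref{C1}, a lift of $E$ to $R\oplus I$ is the
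  same as an automorphism of $E_{R\oplus I[1]}$ lifting the identity
  of $E$. By Lemma~\ref{perfect}, the space of such automorphisms is
  \begin{equation*}
    \Omega^\infty\bigl( \RHom(E,E)\o_RI[1] \bigr) .
  \end{equation*}
  Thus $\GG(\CD)$ has a perfect cotangent complex, dual to
  $\RHom(E,E)[1]$ and compatible with base change.

  Lurie's criterion \cite[Theorem~C.0.9]{HAG} says that a nilcomplete
  cohesive sheaf with a cotangent complex is a derived Artin stack if
  its truncation is an Artin stack. As usual, we identify a functor on
  $\dA$ with its nilcomplete extension, locally almost of finite type,
  to all derived algebras; the deformation-theoretic hypotheses may
  then be checked on $\dA$ \cite[Chapter~1, Section~9]{GR}. Apply the
  criterion to the open subfunctors of $\GG(\CD)$ determined by the
  open geometric substacks of $\GG(t_0\CD)$.
\end{proof}

\section{The derived enhancement}

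In this section, we prove the following theorem. Together with
Theorem~\ref{linear} and Propositions~\ref{derived-linear} and
\ref{tangent}, it gives the main theorem of the introduction.

\begin{theorem}
  \label{equivalence}
  Over an algebraically closed field of any characteristic, $t_0$ is
  an equivalence from derived linear geometric categories to linear
  geometric categories.
\end{theorem}

Both $\infty$-categories have finite limits, computed pointwise, since
locally geometric stacks and perfect complexes are closed under finite
limits. The functor $t_0$ preserves them. We may therefore use the
following form of the approximation theorem of Waldhausen and Cisinski
\cite[Section~7.6]{Cisinski}, whose short proof we recall.

\begin{lemma}
  \label{approximation}
  Let $U$ be a functor between $\infty$-categories with finite limits
  which preserves these limits and reflects equivalences. Suppose that
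  every morphism $C\to U(D)$ is equivalent, over $U(D)$, to the image
  of a morphism with target $D$. Then $U$ is an equivalence.
\end{lemma}
\begin{proof}
  Taking $D$ to be terminal shows that $U$ is essentially surjective.
  Given a morphism $p:Z\to D$ and a section $\sigma$ of $U(p)$, lift
  $\sigma$ to a morphism $D'\to Z$. The composition $D'\to D$ is an
  equivalence, so $\sigma$ is the image of a section of $p$.

  Let $f:S^{n-1}\to\Map(D_1,D_2)$, where $n\ge0$. The extensions of
  $f$ to the disc are the sections of
  \begin{equation*}
    D_1\times_{D_2^{S^{n-1}}}D_2 \longrightarrow D_1 .
  \end{equation*}
  Hence every extension of $U(f)$ comes from an extension of $f$. This
  shows that $U$ is fully faithful.
\end{proof}

It remains to verify the two hypotheses of this lemma for $t_0$.

\begin{lemma}
  \label{conservative}
  A morphism $\Phi:\CD\to\CD'$ of derived linear geometric categories
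  is an equivalence if $t_0\Phi$ is.
\end{lemma}
\begin{proof}
  A morphism of perfect $R$-modules is invertible if it is invertible
  over $\pi_0R$, so $\Phi$ is fully faithful by Lemma~\ref{perfect}.
  Consider a square-zero square $R'=R\times_{R\oplus I[1]}R$. If
  $\Phi$ is an equivalence over $R$, then, being fully faithful over
  $R\oplus I[1]$, it is an equivalence over $R'$. The lemma follows by
  induction, using \ref{C2}.
\end{proof}

The last step is the construction of the derived enhancement, in a
relative form. When $\CD=0$, the category $\CC^+(R)$ below consists of
the objects of $\hC(R)$ which are representable over $\pi_0R$.

\begin{lemma}
  \label{existence}
  Let $\CD$ be a derived linear geometric category, and let
  $\Phi:\CC\to t_0\CD$ be a morphism of linear geometric categories.
  There is a morphism $\CC^+\to\CD$ of derived linear geometric
  categories whose truncation is $\Phi$.
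\end{lemma}
\begin{proof}
  For each $B\in\CA$, the functor $R\mapsto\Perf(B\o R)$ is a cohesive
  \'etale sheaf. Hence so is $\hC$. By Lemma~\ref{perfect}, there is a
  linear morphism
  \begin{equation*}
    y : \CD \longrightarrow \hC , \qquad
    y_X(E) = \RHom\bigl( \Phi(E)_{B\o R},X_{B\o R} \bigr) ,
  \end{equation*}
  where $X\in\CD(R)$ and $E\in\CC(B)$. Let $\CX(R)$ be the
  $\infty$-category of triples $(N,X,\alpha)$, with $N\in\hC(R)$,
  $X\in\CD(R)$ and $\alpha:N\to y_X$. Then $\CX$ is a $\Perf$-module,
  and a cohesive \'etale sheaf.

  The action of $\Phi$ on morphisms gives a transformation
  $h_F\to y_{\Phi(F)}$, and hence a linear morphism
  \begin{equation*}
    \iota : \CC \longrightarrow t_0\CX , \qquad
    \iota(F) = \bigl( h_F , \Phi(F) , h_F\to y_{\Phi(F)} \bigr) .
  \end{equation*}
  For $R\in\CA$, Lemma~\ref{Yoneda} gives
  $\Map(h_F,y_X)\simeq\Map(\Phi(F),X)$. It follows that
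  \begin{equation*}
    \Map\bigl( \iota(F),(N,X,\alpha) \bigr) \simeq
    \Map(h_F,N)\times_{\Map(h_F,y_X)}\Map(\Phi(F),X)
    \simeq \Map(h_F,N) .
  \end{equation*}
  Thus $\iota$ is fully faithful. A triple lies in its essential image
  if and only if $N\simeq h_F$ for some $F$, and the morphism
  $\Phi(F)\to X$ corresponding to $\alpha$ is invertible. The first
  condition may be tested over $R_{\mathrm{red}}$, by
  Theorem~\ref{nil}. So may the second, since the endomorphisms of the
  cone form a perfect complex.

  For $R\in\dA$, let $\CC^+(R)\subset\CX(R)$ be the full subcategory
  of objects whose base change to $\pi_0R$ lies in the essential image
  of $\iota$. These are thick subcategories, so they form a
  $\Perf$-submodule of $\CX$, and $t_0\CC^+\simeq\CC$. It is an
  \'etale sheaf, because $\CX$ and $\CC$ are.

  In a square-zero square $R'=R\times_{R\oplus I[1]}R$, the algebras
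  $\pi_0R'$ and $\pi_0R$ have the same reduction. An object of
  $\CX(R')$ therefore lies in $\CC^+(R')$ if and only if its image in
  $\CX(R)$ lies in $\CC^+(R)$. Since $\CX$ is cohesive, so is $\CC^+$.
  The projection $(N,X,\alpha)\mapsto X$ is the required morphism.
\end{proof}

This completes the proof of Theorem~\ref{equivalence}. We return to
characteristic zero, and record some consequences.

\begin{corollary}
  Let $\CC$ be a stable geometric category, and let $\mathcal{E}$ be
  the universal object over $M=\GG(\CC)$. There is a canonical
  morphism
  \begin{equation*}
    \RHom(\mathcal{E},\mathcal{E})^\vee[-1] \longrightarrow \mathbb{L}_M
  \end{equation*}
  which is bijective on $H^i$ for $i\ge0$ and surjective on $H^{-1}$.
  In particular, the first-order deformations of $E\in\CC(\K)$ are
  classified by $\Ext^1(E,E)$, and $M$ is smooth at $E$ if
  $\Ext^2(E,E)=0$.
\end{corollary}
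\begin{proof}
  This is the obstruction theory, in the sense of Behrend and Fantechi
  \cite{BF}, induced by the inclusion of $M$ in the derived stack
  $\GG(\CC^+)$, of which it is the truncation.
\end{proof}

\begin{corollary}
  Let $\Phi:\CC\to\CC'$ be a morphism of stable geometric categories.
  If $\CC(\K)\to\CC'(\K)$ is fully faithful, then $\GG(\Phi)$ is an
  open immersion. If it is an equivalence, then so is $\Phi$.
\end{corollary}
\begin{proof}
  Extend $\Phi$ to the derived enhancements. A morphism of perfect
  complexes is invertible if it is invertible at every $\K$-point, so
  this extension is fully faithful over every algebra. On stacks of
  objects, it is thus a monomorphism, and it is \'etale by
  Proposition~\ref{tangent}. Hence it is an open immersion. An open
  immersion which is surjective on $\K$-points is an equivalence.
\end{proof}

\begin{example}
  Three of our hypotheses are seen to be necessary by the following
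  examples.
  \begin{enumerate}[label=\alph*)]
  \item The constant sheaf with value $\Perf(\mathbb{F}_2)$ satisfies
    \ref{S1}--\ref{S3}, and has no linear structure.
  \item Let $X$ be an elliptic curve, and let $\CC(R)$ consist of the
    perfect complexes on $X\times\Spec R$ whose determinant is the
    origin of the Picard scheme. These categories are stable and
    satisfy \ref{S1}--\ref{S4}, but they are not idempotent complete.
    The object $\CO_X$ has no nontrivial first-order deformation in
    $\CC$, although $\Ext^1(\CO_X,\CO_X)\ne0$.
  \item In characteristic $p$, let $\CC(R)=\Perf(W_2(R))$, where $W_2$
    denotes Witt vectors of length two. The stack of objects is the
    Greenberg transform of the stack of perfect complexes, and is
    locally geometric. There is no linear structure, since $p$ does
    not act as zero.
  \end{enumerate}
\end{example}

\section{Endomorphism algebras and their nerves}

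We close by describing a stable geometric category $\CC$ in terms of
differential graded algebras. Fix $E\in\CC(\K)$. By
Theorem~\ref{linear}, $\RHom(E,E)$ is represented by a differential
graded algebra $A$ over $\K$ with finite-dimensional cohomology. For a
local Artin algebra $(R,\m)$, let $\mathrm{Def}_E(R)$ be the fibre of
$\GG(\CC)(R)\to\GG(\CC)(\K)$ over $E$.

\begin{theorem}
  There is a natural equivalence
  $\mathrm{Def}_E(R)\simeq N_\bullet(A\o\m)$.
\end{theorem}
\begin{proof}
  Both sides extend to formal moduli problems on differential graded
  local Artin algebras. On the left, take the formal completion of the
  derived stack $\GG(\CC^+)$ at $E$. On the right, use the same
  formula: by the usual induction on small extensions, as in Hinich
  \cite{Hinich} and Getzler \cite{Getzler}, it takes surjections to
  Kan fibrations and quasi-isomorphisms to weak equivalences, and it
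  preserves fibre products. A formal moduli problem is determined by
  its loop space as a group object \cite[Chapter~5,
  Theorem~2.3.2]{GR}, so it suffices to compare loop groups.

  By Lemma~\ref{perfect}, the loop group of $\mathrm{Def}_E(R)$ is the
  fibre over $1$ of the morphism of multiplicative monoids
  \begin{equation}
    \label{monoid}
    \Omega^\infty(A\o R) \longrightarrow \Omega^\infty A .
  \end{equation}
  Now consider the differential graded category whose objects are the
  Maurer--Cartan elements of $A\o\m$, and whose complexes of morphisms
  are $A\o R$, with the differentials
  \begin{equation*}
    a \mapsto da+\mu a-(-1)^{|a|}a\nu .
  \end{equation*}
  Reduction modulo $\m$ is a fibration from this category to $A$,
  regarded as a category with one object. The simplicial set
  $N_\bullet(A\o\m)$ is the fibre of the induced morphism of
  differential graded nerves \cite[Section~1.3.1]{HA}, as one sees
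  from the Maurer--Cartan equations in \cite[Section~8]{BG}. Its loop
  group at $\mu=0$ is therefore also the fibre of \eqref{monoid}.
\end{proof}

When $E$ is a generator, the algebra $A$ determines $\CC$ globally.

\begin{theorem}
  Suppose that $\K$ is uncountable, and that $E$ generates $\CC(\K)$
  as a thick subcategory. Then $\CC(R)\simeq\Perf(A\o R)$, naturally
  in $R\in\CA$.
\end{theorem}
\begin{proof}
  By Theorem~\ref{linear}, there is a fully faithful functor
  $\Perf(A\o R)\to\CC(R)$, whose image is the thick subcategory
  $\langle E_R\rangle$ generated by $E_R$. We must show that it
  contains every object $F\in\CC(R)$.

  Let $T(F)$ be the cone of the evaluation $\RHom(E_R,F)\o_RE_R\to F$.
  This is a linear endofunctor, commuting with base change and
  preserving $\langle E_R\rangle$. Let $f_m:F\to T^m(F)$ be the
  natural morphism; its fibre lies in $\langle E_R\rangle$. At a
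  $\K$-point $x$, it is a composition of $m$ morphisms which vanish on
  $\Ext^*(E,-)$. Since $F_x$ is built from $E$ in finitely many steps,
  the ghost lemma \cite[Lemma~4.11]{Rouquier} shows that $f_m$
  vanishes at $x$ for large $m$.

  We may regard $f_m$ as a class in $H^0$ of the perfect complex
  $Q=\RHom(F,T^m(F))$. The loci in $\Spec R$ where these classes
  vanish are constructible, increase with $m$, and cover the
  $\K$-points. Since $\K$ is uncountable, one of them is all of
  $\Spec R$. Fix such an $m$. By the tensor nilpotence theorem
  \cite[Theorem~3.6]{Thomason}, a class in a perfect complex which
  vanishes over every residue field has a vanishing tensor power. Thus
  $f_m^{\o k}=0$ in $H^0(Q^{\o k})$ for some $k$.

  The composition
  \begin{equation*}
    T^{m(k-1)}(f_m)\circ\dots\circ T^m(f_m)\circ f_m :
    F \longrightarrow T^{mk}(F)
  \end{equation*}
  is the image of $f_m^{\o k}$ under a morphism
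  $Q^{\o k}\to\RHom(F,T^{mk}(F))$, so it is zero. Hence $F$ is a
  summand of its fibre, which lies in $\langle E_R\rangle$.
\end{proof}

Conversely, if $A$ is a smooth and proper differential graded algebra,
then $\CC_A(R)=\Perf(A\o R)$ is a stable geometric category
\cite{TVa}. It is the free $\Perf$-module on the $\K$-linear category
$\Perf(A)$. By Theorem~\ref{linear}, a morphism $\CC_A\to\CC$ is
therefore the same as a $\K$-linear functor $\Perf(A)\to\CC(\K)$. This
gives our last result.

\begin{corollary}
  The functor $A\mapsto\CC_A$ embeds the Morita $\infty$-category of
  smooth and proper differential graded algebras over $\K$ fully
  faithfully in the $\infty$-category of stable geometric categories.
\end{corollary}

\end{document}
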